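\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\HFl}{\mathrm{HF}^{\mathrm{loc}}}

\begin{document}

\title{On the multiplicity of periodic orbits in symplectic disc bundles over aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove a Conley-type version of the almost existence theorem in all dimensions. In a symplectic disc bundle over a closed aspherical manifold, almost every compact energy level enclosing the zero section carries infinitely many periodic orbits. No convexity, contact type or non-degeneracy condition is imposed. We deduce that there are infinitely many closed orbits (i) for every contact form on a prequantization bundle over a closed aspherical manifold and (ii) on almost every non-separating energy level in a rational symplectic torus.
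\end{abstract}

\section{Introduction and main results}
The main dynamical use of the Hofer--Zehnder capacity is the almost existence theorem: if the capacity is finite, then almost every compact energy level of an arbitrary Hamiltonian carries a periodic orbit \cite{HZ,St}. J. Bimmermann \cite{Bi} computed this capacity for twisted disc bundles over closed surfaces with a strong constant magnetic field. Her computation rests on the fact that these are symplectic disc bundles, with a Hamiltonian circle action rotating the fibers. Almost existence is known for such bundles in higher dimensions as well \cite{FHV,GG04,Ma}.

A capacity produces one orbit per level. If the base is aspherical one should expect far more, since Hamiltonian diffeomorphisms of the base have infinitely many periodic points. This is the Conley conjecture, proved in increasing generality in \cite{SZ,FH,Hi,Gi}. In this paper we show that the same multiplicity holds on almost every energy level. Only the complement of the zero section matters, so we work in the following setting.

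\begin{Definition}
An annulus bundle is a connected symplectic manifold $(W,\omega)$ of dimension $2n\geq 4$ with a free Hamiltonian action of $S^1=\R/\Z$ whose moment map $I$ is a proper map onto an open interval. A level of $I$ is a principal circle bundle $P\to B$ over a closed symplectic manifold $(B,\omega_B)$. We call $W$ aspherical if
\begin{itemize}
\item[a)] $[\omega_B]$, $c_1(TB)$ and the Euler class of $P$ vanish on $\pi_2(B)$,
\item[b)] $\pi_1(B)$ is torsion-free.
\end{itemize}
We denote by $\ff$ the free homotopy class of the orbits of the circle action.
\end{Definition}
\noindent
Both conditions hold if $B$ is a $K(\pi,1)$. A closed connected hypersurface that is not null-homologous modulo two separates the two ends of $W$. We call such a hypersurface \emph{essential}. Its upper side is the one containing the end where $I$ is large.

\begin{Theorem}\label{thm1}
Let $W$ be an aspherical annulus bundle. Let $H$ be a smooth function on an open subset of $W$ that is a proper submersion onto an interval. Assume that the levels $Y_k=H^{-1}(k)$ are essential hypersurfaces and that $H$ increases towards their upper side. Then $Y_k$ carries infinitely many simple periodic orbits for almost every $k$.

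More precisely, the following holds for almost every $k$. If $Y_k$ carries only finitely many periodic orbits in the class $\ff$, then it carries a simple periodic orbit in the class $\ff^j$ for every sufficiently large prime $j$, and the number $\mathcal N_k(T)$ of simple orbits on $Y_k$ with period at most $T$ satisfies
$$
\limsup_{T\to\infty}\frac{\log T}{T}\,\mathcal N_k(T)>0.
$$
\end{Theorem}
\noindent
The graph of a time-periodic Hamiltonian on $B$ is an essential hypersurface in $B\times T^*S^1$, and all its translates have the same dynamics. So Theorem \ref{thm1} contains the Conley conjecture for $B$. A general essential hypersurface has no cross section, is not stable and need not be diffeomorphic to $P$.

By a symplectic disc bundle we mean the standard $S^1$-invariant model for a neighborhood of a closed symplectic submanifold of codimension two.

\begin{Corollary}\label{cor}
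Let $E$ be a symplectic disc bundle over a closed $K(\pi,1)$-manifold $B$, and let $H:E\to\R$ be smooth with $\lbrace H\leq k_1\rbrace$ compact. Then for almost every $k\in(\max_BH,k_1)$ the level $H^{-1}(k)$ carries infinitely many simple periodic orbits that are contractible in $E$.
\end{Corollary}
\noindent
This applies near any strict local minimum of a Hamiltonian along such a submanifold $B$, however degenerate. The four-dimensional examples include the twisted disc bundles $(D_\lambda\Sigma,\omega_s)$ of \cite{Bi} over surfaces of curvature $\kappa\leq0$ with $s^2+\kappa\lambda^2>0$.

For hypersurfaces of contact type the exceptional levels disappear, and we obtain the contact Conley conjecture with no assumption on the contact form.

\begin{Theorem}\label{thm2}
Let $(P,\xi)$ be a prequantization bundle over a closed symplectic manifold $(B,\omega_B)$ such that $[\omega_B]$ and $c_1(TB)$ vanish on $\pi_2(B)$ and $\pi_1(B)$ is torsion-free. Every contact form for $\xi$ has infinitely many simple closed Reeb orbits. If the form induces the standard coorientation and has finitely many orbits in the class $\ff$, then it has a simple orbit in the class $\ff^j$ for every sufficiently large prime $j$.
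\end{Theorem}

\begin{Remark}
V. Ginzburg, B. G\"urel and L. Macarini \cite{GGM} proved the existence of infinitely many Reeb orbits for index-admissible contact forms, assuming that $B$ is aspherical and $c_1(\xi)$ is atoroidal. They applied this to low energy levels of non-vanishing magnetic fields on surfaces. Ginzburg and J. Shon \cite{GS} treated non-degenerate forms without the index assumption, using the linking number with the zero section.
\end{Remark}
\noindent
E. Zehnder \cite{Ze} found Hamiltonians on irrational symplectic tori with a whole interval of non-separating levels free of periodic orbits. On rational tori the opposite extreme occurs.

\begin{Theorem}\label{thm3}
Equip $\T^{2n}$, $n\geq2$, with a constant symplectic form with rational periods. Let $H$ be a proper submersion from an open subset of $\T^{2n}$ onto an interval, whose levels are connected and do not separate the torus. Then almost every level carries infinitely many simple periodic orbits.
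\end{Theorem}

\begin{Remark}
Infinitely many orbits on almost every level in certain energy ranges were found for magnetic flows on surfaces in \cite{AMMP,AB15,AB17}, by Lagrangian methods. For Hamiltonians without special structure, the closest result is due to R. Prasad \cite{Pr}. He proves that almost every compact level in $\R^4$ carries two periodic orbits, and infinitely many under a generic condition on the Hamiltonian. His methods are four-dimensional. We know of no earlier result of this kind for arbitrary Hamiltonians in dimension greater than four.
\end{Remark}

\begin{Remark}
Irrational ellipsoids show that Theorem \ref{thm1} fails for $B=\C\mathbb P^{n-1}$. Placed in a Darboux chart, they also show that it fails for null-homologous levels. We do not know whether exceptional levels really occur. The question raised in \cite{Bi}, whether the Hofer--Zehnder capacity is finite for weak magnetic fields on higher genus surfaces, is not answered here.
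\end{Remark}
\noindent
The proof of Theorem \ref{thm1} has three steps.\\
\textit{1. A capacity for each class $\ff^j$:} Floer homology in the lowest degree defines a bounded monotone function $c_j(k)$ of the energy.\\
\textit{2. Excluding iterates:} For large primes $j$ the underlying spectral invariant is never carried by $j$-fold iterates alone. For most orbits this follows from the mean index, as in \cite{SZ}. The remaining ones are the symplectically degenerate extrema of N. Hingston \cite{Hi} and Ginzburg \cite{Gi}, studied for Reeb flows in \cite{GHHM}. We adapt Ginzburg's comparison with model Hamiltonians. Our model is supported near the orbit, so nothing needs to be known about the rest of the level or about nearby levels.\\
\textit{3. Monotonicity:} If $Y_k$ has no simple orbit in the class $\ff^j$, then $c_j$ has infinite derivative at $k$. This is a Floer-theoretic form of M. Struwe's argument \cite{St}; compare \cite{BK}.\\

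\noindent
\textbf{Structure of the paper.}\\
Section \ref{sec2} collects the topological facts and the compactness statement needed to do Floer theory on $W$. In Section \ref{sec3} we recall filtered and local Floer homology and define the spectral invariant. Theorem \ref{thm1} is proved in Section \ref{sec4}, and its consequences in Section \ref{sec5}.

\section{Annulus bundles}\label{sec2}
Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-\dd H$. We put $m=n-1$, and $j$ always denotes a prime.

Theorem \ref{thm1} is local in $k$. After shrinking $W$ and adding a constant to $I$, we may assume that $W=\lbrace 0<I<R\rbrace$ is relatively compact in a larger annulus bundle and that all levels $Y_k$ lie in a compact subset of $W$. The symplectic cut \cite{Le} at $I=0$ and $I=R$ is a closed symplectic manifold $\overline W$. It is an $S^2$-bundle over $B$, and $W$ is the complement of two disjoint symplectic sections $B_-$ and $B_+$. The class $\mathrm{PD}[B_+]-\mathrm{PD}[B_-]$ is, up to sign, the pullback of the Euler class, and $[\omega]-R\,\mathrm{PD}[B_+]$ is the pullback of $[\omega|_{B_-}]$. The reduced classes at different levels differ by multiples of the Euler class, so all of them vanish on $\pi_2(B)$. Hence
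\begin{equation}\label{spheres}
\omega(A)=R\,A\cdot B_+=R\,A\cdot B_-\qquad\text{for all }A\in\pi_2(\overline W).
\end{equation}

\begin{Lemma}\label{top}
\begin{itemize}
\item[(i)] The class $\ff$ is central and has infinite order. A periodic orbit in the class $\ff$ is simple. A periodic orbit in the class $\ff^j$ is either simple or the $j$-fold iterate of an orbit in the class $\ff$.
\item[(ii)] The classes $[\omega]$ and $c_1(TW)$ vanish on spheres in $W$ and on tori swept out by loops in a class $\ff^q$, $q\in\Z$.
\end{itemize}
\end{Lemma}
\begin{proof}
The Euler class vanishes on $\pi_2(B)$, so $\pi_1(W)$ is a central extension of $\pi_1(B)$ by $\Z=\langle\ff\rangle$. As $\pi_1(B)$ is torsion-free, every root of a power of $\ff$ is a power of $\ff$. This gives (i). On $W$ the classes in (ii) are the pullbacks of $[\omega_B]$ and $c_1(TB)$. A torus as in (ii) projects to a torus in $B$ with a contractible generator, and such a torus is homologous to a sphere.
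\end{proof}
\noindent
By (ii), a loop $y$ in the class $\ff^j$ has a well-defined area $\mathcal A(y)$, obtained by integrating $\omega$ over a cylinder from a reference loop. We normalize it so that a $j$-fold orbit of the circle action at level $I$ has area $jI$. The linearized circle action trivializes $TW$ along its orbits. By (ii) this determines a homotopy class of trivializations along every loop in a class $\ff^q$, compatible with iteration. We call it the \emph{reference trivialization}, and all indices refer to it.

A Hamiltonian $G:S^1\times W\to\R$ is \emph{admissible} if it is constant near each end. A neighborhood of $B_\pm$ in $\overline W$ is a disc bundle in a Hermitian line bundle with connection form $\tau$. We use tame almost complex structures that, near $B_\pm$, are the sum of the standard structure on the fibers and the horizontal lift of a compatible structure on $B_\pm$.

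\begin{Lemma}\label{confine}
Let $u_i:\R\times S^1\to W$ solve Floer's equation for a compact family of admissible Hamiltonians, or of homotopies of such. Assume that the $u_i$ have uniformly bounded energy and are asymptotic to orbits in the class $\ff^j$. Then they stay in a compact subset of $W$.
\end{Lemma}
\begin{proof}
Suppose that the $u_i$ approach $B_+$; the case of $B_-$ is the same. Choose $p_i$ where $I\circ u_i$ is maximal. After translating the domains and passing to a subsequence, $p_i\to p$, and the $u_i$ converge on compact sets, up to bubbling, to a finite energy solution $u$ in $\overline W$.

Suppose that a bubble tree of class $A$ forms at a point $q$. Choose a section $B_*\in\lbrace B_+,B_-\rbrace$ that misses $u(q)$, and a small disc $D$ around $q$ with $u(D)\cap B_*=\emptyset$. For large $i$ the intersection number of $u_i|_D$ with $B_*$ is $A\cdot B_*$, which is positive by \eqref{spheres}. But $u_i$ misses $B_*$. So there are no bubbles and the convergence is in $C^\infty_{\mathrm{loc}}$.

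Near $B_+$ the map $u$ is holomorphic. Each point of $u^{-1}(B_+)$ is therefore either an interior point or an isolated positive intersection, and the latter would persist for $u_i$. As $u(p)\in B_+$, it follows that $u$ lies in $B_+$. By removal of singularities it is a holomorphic sphere in $B_+$, hence constant.

Let $v_i$ be the logarithm of the norm of $u_i$ in the normal bundle of $B_+$. It is defined on any given compact set once $i$ is large. The Cauchy--Riemann equation gives $*\dd v_i=\pm2\pi u_i^*\tau$. Since $\dd\tau$ is pulled back from $B$ and $u$ is constant, $\Delta v_i\to0$ locally uniformly. The functions $v_i-v_i(p_i)$ are non-negative, so by Harnack's inequality and elliptic estimates they converge to zero in $C^1_{\mathrm{loc}}$. Thus the integral of $\tau$ over the loop $u_i(0,\cdot)$ tends to zero. On the other hand this loop represents $\ff^j$ and projects to a $C^1$-small loop in $B$, so the integral tends to $j$. This is a contradiction.
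\end{proof}

\section{Capacities via Floer homology}\label{sec3}

\subsection{Filtered and local Floer homology}
From now on, an \emph{orbit} of an admissible Hamiltonian $G$ means a one-periodic orbit in the class $\ff^j$. Its action is
$$
\mathcal A_G(y)=\mathcal A(y)-\int_0^1G(t,y(t))\,\dd t.
$$
The set $\mathrm{Spec}(G)$ of actions of orbits is compact and has measure zero. By Lemmas \ref{top} and \ref{confine}, the usual construction gives Floer homology groups $\HF^{(a,b)}_*(G)$ with $\Z_2$-coefficients for $a,b\notin\mathrm{Spec}(G)$. We write $\HF^{<b}_*$ if $a=-\infty$, and endpoints are always taken outside the relevant spectra. The grading is the Conley--Zehnder index, normalized so that a non-degenerate maximum with small Hessian has index $-n$.

We use the following standard properties \cite{BPS,Po}.
\begin{itemize}
\item[(F1)] Each triple $a<b<c$ gives a long exact sequence. For $G\leq G'$ there are continuation maps $\HF^{(a,b)}_*(G)\to\HF^{(a,b)}_*(G')$. They are functorial and commute with these sequences.
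\item[(F2)] If $a$ and $b$ stay outside the spectrum along a homotopy, then the groups at its two ends are isomorphic. If the homotopy is monotone, the continuation map is an isomorphism.
\item[(F3)] If the orbits with action in $(a,b)$ form a connected Morse--Bott manifold, then $\HF^{(a,b)}_*(G)$ is the homology of this manifold, up to a shift in degree.
\end{itemize}
An isolated compact set $\Gamma$ of orbits of action $c$ has local Floer homology groups $\HFl_*(G,\Gamma)$. For these we use the following facts; see \cite[Sec.~3]{Gi}, \cite[Secs.~2--3]{GG10} and, for sets of orbits, \cite{Po,Mc}.
\begin{itemize}
\item[(L1)] For small $\eta>0$ the group $\HFl_*(G,\Gamma)$ is a direct summand of $\HF^{(c-\eta,c+\eta)}_*(G)$. If finitely many such disjoint sets contain all orbits of action $c$, their local groups add up to the whole group.
\item[(L2)] Let $G\leq G'$, and let $\Gamma$ be an isolated set of orbits of action $c$ for both. For small $\eta$ the projections in (L1) intertwine the continuation map with a map $\HFl_*(G,\Gamma)\to\HFl_*(G',\Gamma)$. These local maps are functorial. They are isomorphisms if $\Gamma$ is uniformly isolated along a monotone homotopy from $G$ to $G'$.
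\item[(L3)] In dimension $2d$, an orbit of mean index $\Delta$ splits under a small non-degenerate perturbation into orbits with index in $[\Delta-d,\Delta+d]$. The endpoints are excluded unless all its Floquet multipliers equal one \cite{SZ}.
\item[(L4)] The local homology of an isolated orbit is determined by its mean index and the germ of the time-one map. It satisfies the K\"unneth formula and is constant along uniformly isolated homotopies. If $0$ is an isolated critical point of a function $F$ on $\C^d$ with small Hessian, then $\HFl_*(-F,0)$ is the local Morse homology of $F$ in degree $*+d$.
\end{itemize}
The reason for (L1) and (L2) is that the trajectories involved have energy at most $2\eta$. Their loops are then close to orbits and move slowly, so they cannot pass from $\Gamma$ to the other orbits or back.

\subsection{A spectral invariant}
\begin{Definition}
A step on $[u,v]$ of depth $M$ is a smooth non-decreasing function $g:\R\to\R$ with $g=-M$ on $(-\infty,u]$ and $g=0$ on $[v,\infty)$, such that $g'=j$ at exactly two points $t_-<t_+$ and $g''(t_+)<0$.
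\end{Definition}
\noindent
Since $g'<j$ outside $[t_-,t_+]$, we have
\begin{equation}\label{corners}
jt_--g(t_-)\geq ju+M,\qquad jt_+-g(t_+)\leq jv.
\end{equation}
Let $[u,v]\subset(0,R)$ and $M>jR$. The orbits of $g\circ I$ form two copies of $P$, with actions $jt_\pm-g(t_\pm)$. By \eqref{corners} the copy at $t_-$ has action greater than $jR$. The copy at $t_+$ has action in $(0,jR)$. In the reference trivialization it is a Morse--Bott maximum, so (F3) gives
\begin{equation}\label{model}
\HF^{<jR}_{-n}(g\circ I)=H_0(P;\Z_2)=\Z_2.
\end{equation}
Fix such a step $g_0$ for which $\lbrace I\leq v\rbrace$ lies below all the levels $Y_k$ and $g_0''$ has a single zero in $(u,v)$. Put $G_0=g_0\circ I$. Let $\mathcal G$ be the set of admissible Hamiltonians $G\leq G_0$ that vanish near the upper end. For $G\in\mathcal G$ define
$$
\ell_j(G)=\inf\big\lbrace a<jR\ \big\vert\ \HF^{<a}_{-n}(G)\to\HF^{<jR}_{-n}(G_0)\text{ is non-zero}\big\rbrace.
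$$

\begin{Lemma}\label{spectral}
For $G,G'\in\mathcal G$ the following hold.
\begin{itemize}
\item[(i)] $0<\ell_j(G)<jR$.
\item[(ii)] If $G\leq G'$, then $\ell_j(G)\geq\ell_j(G')$. In general $|\ell_j(G)-\ell_j(G')|\leq\max|G-G'|$.
\item[(iii)] For $c=\ell_j(G)$ and all small $\eta>0$, the map $\HF^{<c+\eta}_{-n}(G)\to\HF^{(c-\eta,c+\eta)}_{-n}(G)$ is non-zero.
\end{itemize}
\end{Lemma}
\begin{proof}
Deform $g_0$ by affine changes of its variable that move $u$ and $v$ to the right within $(0,R)$, and by multiplication with increasing constants. This is a decreasing family of steps of depth greater than $jR$, and it reaches a step $g_1$ with $g_1\circ I\leq G$. By (F2) and \eqref{corners} there is an $a<jR$ for which $\HF^{<a}_{-n}(g_1\circ I)\to\HF^{<jR}_{-n}(G_0)$ is an isomorphism. It is non-zero by \eqref{model} and factors through $\HF^{<a}_{-n}(G)$, so $\ell_j(G)<jR$. The lower bound holds because $\HF^{<a}_*(G_0)=0$ for small $a>0$.

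Monotonicity follows from (F1). The Lipschitz bound follows from (F1) and the identity $\HF^{<a}_*(G)=\HF^{<a+\varepsilon}_*(G-\varepsilon)$, applied with $\varepsilon=\max|G-G'|$.

For (iii), take a class in $\HF^{<c+\eta}_{-n}(G)$ with non-zero image in $\HF^{<jR}_{-n}(G_0)$. It does not come from $\HF^{<c-\eta}_{-n}(G)$, so the claim follows from the exact sequence.
\end{proof}
\noindent
The capacity of the region below $Y_k$ in the class $\ff^j$ is
$$
c_j(k)=\sup\lbrace\ell_j(G)\ \vert\ G\in\mathcal G,\ G=0\text{ on the upper side of }Y_k\rbrace.
$$
This is a non-decreasing function of $k$ with values in $[0,jR]$. It is therefore differentiable almost everywhere, and
\begin{equation}\label{integral}
\int c_j'(k)\,\dd k\leq jR.
\end{equation}

\section{Proof of Theorem \ref{thm1}}\label{sec4}
Throughout this section $Y=Y_k$ is a level with only finitely many periodic orbits in the class $\ff$. Let $\mathcal X$ be the set of these orbits. They are simple by Lemma \ref{top}.

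\subsection{Normal forms}
Let $x\in\mathcal X$, and let $\varphi:(\C^m,0)\to(\C^m,0)$ be the germ of its return map in Darboux coordinates on a transversal. Denote by $\Delta(x)$ the mean index of the transverse linearized flow along $x$, in the trivialization induced by the reference one. The fixed point $0$ of $\varphi$ is isolated because $\mathcal X$ is finite. For large primes $j$, no eigenvalue of $\dd\varphi(0)$ other than one is a $j$-th root of unity. Then $0$ is also an isolated fixed point of $\varphi^j$, by \cite[Prop.~1.3]{GG10}. We write $\HFl_*(\varphi^j)$ for its local homology, graded so that the mean index is $j\Delta(x)$.

Equip $\C^m\times S^1\times\R$ with coordinates $(z,\theta,r)$ and the form $\omega_0+\dd r\wedge\dd\theta$. We write $a=\pi|z|^2$; this function generates the rotation $z\mapsto e^{2\pi it}z$. Let $h(z,\theta)$ be a function that vanishes along $z=0$ together with its differential, such that the time-periodic Hamiltonian $-h$ generates $\varphi$ with mean index $\Delta(x)$. Such functions exist: take any Hamiltonian generating the germ, and correct the index by a loop of unitary maps.

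Near $x$ and near $\lbrace z=0\rbrace$ respectively, the hypersurfaces $Y$ and $\lbrace r=h\rbrace$ are both the mapping torus of $\varphi$, with the same restricted two-form. By the coisotropic neighborhood theorem \cite{Go} there is a symplectic chart around $x$ in which
\begin{equation}\label{chart}
x=\lbrace z=0,\ r=0\rbrace,\qquad Y=\lbrace r=h(z,\theta)\rbrace,
\end{equation}
and the upper side of $Y$ is $\lbrace r>h\rbrace$. The mean indices agree, so the chart induces the reference trivialization along $x$.

Let $f$ be a step on a small interval around zero. The Hamiltonian $f(r-h)$ has a circle $\Gamma$ of orbits that run $j$ times through $\lbrace z=0,\ r=t_+\rbrace$.

\begin{Lemma}\label{pendulum}
Let $h$ be any function vanishing to first order along $z=0$, and let $\varphi$ be the time-one map of $-h$. If $0$ is an isolated fixed point of $\varphi^j$, then $\Gamma$ is isolated, and for every degree $d$
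$$
\dim\HFl_d(f(r-h),\Gamma)\leq\dim\HFl_{d+1}(\varphi^j)+\dim\HFl_d(\varphi^j).
$$
\end{Lemma}
\begin{proof}
Let $\varphi^\theta$ be the flow of $-h$, and lift $\theta$ to $\R$. Then $z'=(\varphi^\theta)^{-1}(z)$, $\theta$ and $\rho=r-h$ are symplectic coordinates. In them the flow of $f(\rho)$ only moves $\theta$, with speed $f'(\rho)$. So the orbits near $\Gamma$ are given by $\rho=t_+$ and $\varphi^j(z')=z'$, and $\Gamma$ is isolated.

Add $\varepsilon\cos2\pi(\theta-jt)$ to the Hamiltonian near $\Gamma$. Then $z'$ is still constant, and $(\psi,\rho)=(\theta-jt,\rho)$ follows the pendulum $f(\rho)-j\rho+\varepsilon\cos2\pi\psi$. For small $\varepsilon$, the only one-periodic solutions of the pendulum near $\rho=t_+$ are its maximum and its saddle. They are non-degenerate, with indices $-1$ and $0$. Hence $\Gamma$ splits into two isolated orbits. At each of them the time-one map is the product of $\varphi^j$ with the time-one map of the pendulum. The inequality follows from the K\"unneth formula and the exact sequence.
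\end{proof}

\begin{Lemma}\label{types}
For each $x\in\mathcal X$ the function $h$ in \eqref{chart} can be chosen, independently of $j$, so that one of the following holds for all large primes $j$.
\begin{itemize}
\item[(A)] $\HFl_{-n}(\varphi^j)=\HFl_{-m}(\varphi^j)=0$.
\item[(B)] $\HFl_{-n}(\varphi^j)=0$ and $\HFl_{-m}(\varphi^j)=\Z_2$. Moreover $h\geq h_0(a)$ for a smooth strictly increasing function $h_0$ with $h_0(0)=0$, and the quadratic part of $h(\cdot,\theta)$ at $z=0$ depends only on $\mathrm{Im}\,z$.
\end{itemize}
\end{Lemma}
\begin{proof}
If $\Delta(x)\neq0$, or if $\Delta(x)=0$ and $\dd\varphi(0)$ is not unipotent, then (A) follows from (L3). So assume that $\Delta(x)=0$ and $\dd\varphi(0)$ is unipotent.

The germ $\varphi$ has a generating function $F$ with $F(0)=0$, defined by
$$
\varphi(z)-z=-X_F\Big(\frac{z+\varphi(z)}{2}\Big).
$$
This definition is invariant under linear symplectic changes of coordinates. The origin is an isolated critical point of $F$, and $\dd X_F(0)$ is nilpotent. For $t\in[0,1]$ the germs $\varphi_t$ with generating function $tF$ are therefore well defined. Differentiating in $t$ shows that this isotopy is generated by $-K_t$, where
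$$
K_t=F\circ\big(\mathrm{id}-\tfrac t2X_F\big)^{-1}.
$$
Choose a smooth non-decreasing surjection $\beta:[0,1]\to[0,1]$ that is constant near the endpoints, and put $\tilde h(z,\theta)=\beta'(\theta)K_{\beta(\theta)}(z)$. Then $-\tilde h$ generates $\varphi$. Its linearized flow is unipotent, so its mean index is zero.

We compute the local homology as in \cite{Gi,GG10}. Fix $j$ and let $\varepsilon\ll1/j$. A nilpotent element of $\mathfrak{sp}(2m,\R)$ has arbitrarily small conjugates. So in suitable linear symplectic coordinates $\|\dd^2F\|\leq\varepsilon$ near zero, and there $|X_{K_t}-X_F|\leq C\varepsilon|X_F|$ for a universal constant $C$. Let $z(\theta)$ be a solution near zero for a convex combination of $-\tilde h$ and $-\beta'F$. Along it $X_F$ changes by at most $O(j\varepsilon)|X_F(z(0))|$, so
$$
z(j)-z(0)=-jX_F(z(0))+O(j^2\varepsilon)\,|X_F(z(0))|.
$$
Hence the origin is a uniformly isolated $j$-periodic solution for all these Hamiltonians. By (L4), $\HFl_d(\varphi^j)$ is the local Morse homology of $F$ in degree $d+m$. It vanishes for $d=-n$. For $d=-m$ it is $\Z_2$ if $F$ has a strict local minimum at zero, and it vanishes otherwise. In the latter case (A) holds.

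Suppose that $F$ has a strict local minimum. Its Hessian is positive semi-definite with nilpotent Hamiltonian matrix. By \cite[Thm.~21.5.3]{Ho} it is a sum of squares of some of the coordinates $\mathrm{Im}\,z_i$, after a linear symplectic change of coordinates which we now fix. All $K_t$ then have the same Hessian as $F$, and they are positive on a common punctured neighborhood of zero. Choose a smooth strictly increasing function $h_0$, flat at zero, with $K_t\geq h_0(a)$ near zero for all $t$. Thus $\tilde h\geq\beta'h_0(a)$.

The time-one map of the Hamiltonian $(\beta(\theta)-\theta)h_0(a)$ preserves $a$ and $\theta$, and adds $(1-\beta')h_0(a)$ to $r$. It sends the graph of $\tilde h$ to the graph of a function $h\geq h_0(a)$. This map is tangent to the identity to infinite order along $z=0$, so $h$ and $\tilde h$ have the same quadratic part. Thus (B) holds.
\end{proof}
\noindent
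Fix disjoint charts as in Lemma \ref{types}. Fix a smooth function $\rho:W\to\R$ that has $Y$ as a regular zero set, is positive on the upper side and is constant near the ends. We choose it so that, for some constants $a_0,b>0$,
$$
\rho=r-h\qquad\text{on the box}\qquad N_x=\lbrace a\leq8a_0,\ |r|\leq4b\rbrace
$$
around each $x\in\mathcal X$. In case (B) we shrink $a_0$ so that $h_0(a)\leq h\leq b$ on $N_x$. None of these choices depends on $j$.

\subsection{Iterates do not carry the spectral invariant}
Let $f$ be a step on $[-3\delta,0]$ of depth $M$, where $3\delta<b$ is small, and put $G=f\circ\rho$. For large $M$ we have $G\in\mathcal G$. Each $x\in\mathcal X$ gives a circle $\Gamma_x$ of orbits of $G$, with action
$$
e_x=j\mathcal A(x)+jt_+-f(t_+).
$$
Here $j\mathcal A(x)$ is the area of the $j$-fold iterate of $x$.

\begin{Proposition}\label{key}
There is a number $j_0$, independent of $\delta$ and $f$, with the following property. If $j\geq j_0$ is prime and $M$ is large, then $\ell_j(G)$ is the action of an orbit of $G$ that lies in none of the circles $\Gamma_x$.
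\end{Proposition}
\noindent
The main work concerns orbits of type (B). We fix one such orbit $x$ for the next two lemmas and write $\Gamma=\Gamma_x$ and $e=e_x$. We assume $M>3j\delta+5a_0+1$.

\subsubsection{The model Hamiltonian}
Choose a smooth function $w:[0,8a_0]\to\R$ with the following properties.
\begin{itemize}
\item On $[0,5a_0]$ it is convex, with $w'>0$ for $a>0$ and $w'=\frac32$ for $a\geq a_0$. It vanishes to infinite order at zero, and $w\leq h_0$ near zero.
\item On $[5a_0,6a_0]$ the derivative $w'$ decreases from $\frac32$ to $0$.
\item On $(6a_0,8a_0]$ we have $w'<0$, and $w(7a_0)\leq-3bj$.
\end{itemize}
Near zero one can take the second primitive of $h_0$. We choose $w|_{[0,6a_0]}$ independently of $j$. Then $w/j\leq h_0$ on all of $[0,8a_0]$ as soon as $j$ is large. This condition and Lemma \ref{types} determine $j_0$.

Let $\chi(r)$ be non-decreasing, with $\chi=0$ for $r\leq-3b$ and $\chi=1$ for $r\geq-b$. On $N_x$ put
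$$
G_w=\chi(r)\,f\big(r-w(a)/j\big).
$$
This function vanishes where $r\leq-3b$, where $r\geq b$ and where $a\geq7a_0$. We extend it by zero to an admissible Hamiltonian on $W$. Since $f$ is non-positive and non-decreasing and $w/j\leq h$, we have $G\leq G_w$. The circle $\Gamma$ is also an isolated set of orbits of $G_w$, with the same action $e$.

\begin{Lemma}\label{vanish}
For small $\eta>0$ we have $\HF^{<e+\eta}_{-n}(G_w)=0$.
\end{Lemma}
\begin{proof}
We first deform $w$. Since $w(4a_0)\geq\frac92a_0$, there is a function $w_1$ that agrees with $w$ near $[5a_0,8a_0]$, is convex on $[0,5a_0]$, and satisfies $w_1(0)=0$ and $1<w_1'\leq\frac32$ there. Put $w_\nu=(1-\nu)w+\nu w_1$ for $\nu\in[0,1]$, and define $G_{w_\nu}$ by the same formula as $G_w$.

All orbits of $G_{w_\nu}$ lie in $N_x$, and $a$ and $r$ are constant along them. They are characterized by
$$
\partial_rG_{w_\nu}=\chi'f+\chi f'=j,
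$$
together with the condition that $a=0$ or that $l=\partial_aG_{w_\nu}=-\chi f'w_\nu'/j$ is an integer. Since $\chi'f\leq0$, every orbit has $\chi f'>0$. An orbit with $a>0$ has mean index $2ml$.

\emph{Orbits with $a>6a_0$.} These do not depend on $\nu$ and have $l\geq1$. By (L3) they contribute only generators of degree at least $2m-n\geq0$.

\emph{Orbits with $a\leq6a_0$.} Here $w_\nu\geq0$, so $f'>0$ implies $r\geq-3\delta$ and $\chi=1$. Thus $r-w_\nu(a)/j=t_\pm$. For $a>0$ we have $l=-w_\nu'(a)\in\lbrace0,-1\rbrace$. The action is
$$
j\mathcal A(x)+jr+la-f(t_\pm)=j\mathcal A(x)+\big(jt_\pm-f(t_\pm)\big)+\big(w_\nu(a)-aw_\nu'(a)\big).
$$
For $a\leq5a_0$ the last bracket lies in $[-5a_0,0]$, by convexity. For $a\in[5a_0,6a_0]$ it is at least $w(5a_0)-5a_0\geq a_0$. By \eqref{corners} and the choice of $M$, the orbits at $t_-$ have action greater than $e+1$. The orbits at $t_+$ have action at most $e$ if $a\leq5a_0$, and at least $e+a_0$ otherwise.

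Let $\eta<\min(a_0,1)$ with $e+\eta\notin\mathrm{Spec}(G_w)$. The list shows that $e+\eta\notin\mathrm{Spec}(G_{w_\nu})$ for every $\nu$, so by (F2) we may replace $w$ by $w_1$. Since $1<w_1'<2$ on $[0,5a_0]$, the only orbits of $G_{w_1}$ with $a\leq6a_0$ and action below $e+\eta$ are those of $\Gamma$. Along $\Gamma$ the transverse linearized flow is $e^{-2\pi iw_1'(0)t}$, which has index $-3m$. By Lemma \ref{pendulum}, the circle $\Gamma$ contributes only in degrees $-3m-1$ and $-3m$. Both are smaller than $-n=-m-1$. So no orbit contributes in degree $-n$.
\end{proof}

\subsubsection{Local comparison}
\begin{Lemma}\label{inject}
The map $\HFl_{-n}(G,\Gamma)\to\HFl_{-n}(G_w,\Gamma)$ is injective.
\end{Lemma}
\begin{proof}
By Lemmas \ref{pendulum} and \ref{types} the source has dimension at most one. It is enough to show that the map is non-zero.

By (B) there is a constant $C>0$ such that, for every $\varepsilon>0$, the quadratic form
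$$
Q(z)=\varepsilon|\mathrm{Re}\,z|^2+C|\mathrm{Im}\,z|^2
$$
satisfies $Q\geq h$ near $z=0$. Choose $\varepsilon$ with $2\sqrt{C\varepsilon}<\pi/j$. Increase $h$ in a small neighborhood of $z=0$ so that it equals $Q$ near $z=0$, and change $G=f(r-h)$ accordingly. This gives a Hamiltonian $G_Q\leq G$ that equals $f(r-Q)$ near $\Gamma$. For $G_Q$ the circle $\Gamma$ is Morse--Bott and has transverse index $-m$. Its local homology is therefore $H_*(S^1;\Z_2)$, placed in degrees $-n$ and $-n+1$. In particular $\HFl_{-n}(G_Q,\Gamma)=\Z_2$.

Join $G_Q$ to $G_w$ by a monotone homotopy that near $\Gamma$ equals $f(r-h_\nu)$, where
$$
h_\nu=(1-\nu)Q+\nu\,w(a)/j.
$$
Such a homotopy is obtained by patching with the linear one. In suitable linear symplectic coordinates $Q=\sqrt{C\varepsilon}\,|z|^2$. Since $w$ is flat at zero, in these coordinates the Hessians of all the $h_\nu$ have norm less than $2\pi/j$ on a fixed ball. By Yorke's estimate \cite{Yo}, all $j$-periodic solutions of $-h_\nu$ in this ball are constant. The radial derivative of $h_\nu$ is positive away from the origin, so the origin is the only constant solution. Thus $\Gamma$ is uniformly isolated along the homotopy, and by (L2) the composition
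$$
\HFl_{-n}(G_Q,\Gamma)\to\HFl_{-n}(G,\Gamma)\to\HFl_{-n}(G_w,\Gamma)
$$
is an isomorphism. Hence the second map is non-zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Put $c=\ell_j(G)$ and suppose that every orbit of action $c$ lies in one of the circles $\Gamma_x$. By Lemma \ref{spectral}(iii) and (L1), for small $\eta$ there is an $x\in\mathcal X$ with $e_x=c$ such that the map
$$
\HF^{<c+\eta}_{-n}(G)\to\HFl_{-n}(G,\Gamma_x)
$$
is non-zero. If $x$ had type (A), the target would vanish by Lemma \ref{pendulum}. So $x$ has type (B). By (F1) and (L2) the square
$$
\begin{array}{ccc}
\HF^{<c+\eta}_{-n}(G)&\longrightarrow&\HFl_{-n}(G,\Gamma_x)\\[1mm]
\downarrow&&\downarrow\\[1mm]
\HF^{<c+\eta}_{-n}(G_w)&\longrightarrow&\HFl_{-n}(G_w,\Gamma_x)
\end{array}
$$
commutes. The top map is non-zero and the right map is injective by Lemma \ref{inject}. But the lower left group vanishes by Lemma \ref{vanish}, a contradiction.
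\end{proof}

\subsection{The monotonicity argument}
Fix a constant $C_0$ such that $Y_{k-C_0\delta}\subset\lbrace\rho\leq-3\delta\rbrace$ for all small $\delta>0$. It does not depend on $j$.

\begin{Proposition}\label{struwe}
Let $j\geq j_0$ be prime and $T>j$. Assume that $c_j$ is differentiable at $k$ and that $X_\rho$ has no simple periodic orbit on $Y$ in the class $\ff^j$ with period at most $4T$. Then $C_0\,c_j'(k)\geq T$.
\end{Proposition}
\begin{proof}
We claim that the following holds for small $\delta$.
\begin{itemize}
\item[$(*)$] Every periodic orbit of $X_\rho$ in $\lbrace-\delta\leq\rho\leq0\rbrace$ with class $\ff^j$ and period at most $4T$ is the $j$-fold iterate of a circle $\lbrace z=0,\ r=\mathrm{const}\rbrace$ in one of the boxes $N_x$. In particular its period is $j$.
\end{itemize}
Indeed, a sequence of such orbits with $\delta\to0$ has a subsequence converging to an orbit on $Y$ with class $\ff^j$ and period at most $4T$. By the assumption and Lemma \ref{top}, the limit is the $j$-fold iterate of some $x\in\mathcal X$. In $N_x$ all levels of $\rho$ have the same return map $\varphi$, and zero is an isolated fixed point of $\varphi^j$. This proves $(*)$.

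Fix such a $\delta$, and let $G'\in\mathcal G$ vanish on the upper side of $Y_{k-C_0\delta}$. Choose a step $f_0$ on $[-3\delta,0]$ with
$$
f_0'=T\ \text{ on }[-\delta,-\delta/2],\qquad f_0'\leq T\ \text{ on }[-\delta/2,0].
$$
We take its depth so large that $f_0\circ\rho\leq G'$ and Proposition \ref{key} applies. Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-\delta]$ and to $0$ on $[-\delta/2,\infty)$, with $-3/\delta\leq\zeta'\leq0$. For $\mu\in[0,T\delta]$ the function
$$
f_\mu=f_0-\mu\zeta
$$
is again a step on $[-3\delta,0]$, and $f_\mu'\leq4T$ on $[-\delta,0]$.

The orbits of $f_\mu\circ\rho$ are the periodic orbits of $X_\rho$ with class $\ff^j$ and period $f_\mu'(\rho)$. By $(*)$, those in $\lbrace\rho\geq-\delta\rbrace$ are exactly the orbits in the circles $\Gamma_x$. Those in $\lbrace\rho<-\delta\rbrace$ are orbits of $f_0\circ\rho$, with action raised by $\mu$. Proposition \ref{key} therefore gives
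$$
\ell_j(f_\mu\circ\rho)-\mu\in\mathrm{Spec}(f_0\circ\rho)\qquad\text{for all }\mu\in[0,T\delta].
$$
The left side is continuous in $\mu$ and the spectrum has measure zero, so the left side is constant. With Lemma \ref{spectral}(ii) we get
$$
c_j(k)\geq\ell_j(f_{T\delta}\circ\rho)=\ell_j(f_0\circ\rho)+T\delta\geq\ell_j(G')+T\delta.
$$
Taking the supremum over $G'$ yields $c_j(k)-c_j(k-C_0\delta)\geq T\delta$. Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $A_N(k)$ be the average of $c_j'(k)/j$ over the primes $j\leq N$. By \eqref{integral} we have $\int A_N\,\dd k\leq R$. Using Fatou's lemma, we see that for almost every $k$ all the functions $c_j$ are differentiable at $k$ and $\liminf_NA_N(k)<\infty$. Fix such a $k$.

If $Y_k$ has infinitely many orbits in the class $\ff$, they are all simple and we are done. Otherwise apply Proposition \ref{struwe} with $T=2j+C_0c_j'(k)$. For every prime $j\geq j_0$ it gives a simple orbit in the class $\ff^j$ whose period for $X_\rho$ is at most $4T$. These orbits are distinct, since their classes are. On $Y_k$ the fields $X_H$ and $X_\rho$ differ by a positive factor. So the period of this orbit for $X_H$ is at most $C_1(j+c_j'(k))$, with $C_1$ independent of $j$.

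Finally, there are a constant $A>0$ and arbitrarily large $N$ with $A_N(k)\leq A$. For such $N$, at least half of the primes $j\leq N$ satisfy $c_j'(k)\leq2Aj$. Those that also satisfy $j\geq j_0$ give simple orbits with period at most $C_1(1+2A)N$. The estimate for $\mathcal N_k$ now follows from the prime number theorem.
\end{proof}

\section{Proofs of the applications}\label{sec5}

\begin{proof}[Proof of Corollary \ref{cor}]
The complement $W$ of the zero section in the open disc bundle is an aspherical annulus bundle. Let $k\in(\max_BH,k_1)$ be a regular value. A generic path from the zero section to the outer end crosses $H^{-1}(k)$ an odd number of times, so some component of $H^{-1}(k)$ is essential. Theorem \ref{thm1} applies to $H$ or to $-H$ on a collar of this component. The orbits it provides lie in classes $\ff^q$ and are contractible in $E$. By Sard's theorem, countably many such collars cover almost all values.
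\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\tau$ be a connection form with $\xi=\ker\tau$. The symplectization $W=(P\times(0,\infty),\dd(I\tau))$ is an annulus bundle. It is aspherical, because the Euler class is proportional to $[\omega_B]$. Up to sign, a contact form for $\xi$ is $u\tau$ with $u>0$. The levels of $H=I/u$ are essential, and on each of them the Hamiltonian flow is the Reeb flow of $u\tau$. It suffices to apply Theorem \ref{thm1} to one non-exceptional level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
A connected, cooriented, non-separating hypersurface in $\T^{2n}$ is Poincar\'e dual to a primitive class in $H^1(\T^{2n};\Z)$. Let $W=\T^{2n-1}\times\R$ be the corresponding infinite cyclic cover. The Hamiltonian vector field of the linear coordinate on $\R$ is constant, non-zero and tangent to $\T^{2n-1}$. It is rational because the symplectic form is. A multiple of this coordinate therefore generates a free circle action with reduced space $\T^{2n-2}$, so $W$ is an aspherical annulus bundle. A collar of the hypersurface lifts diffeomorphically to $W$, and the lifted levels are essential. After replacing $H$ by $-H$ if necessary, Theorem \ref{thm1} applies.
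\end{proof}

\end{document}
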